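\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Y}{\mathbb Y}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tD}{\widetilde D}
\newcommand{\tU}{\widetilde U}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Rem}{Rem}

\title[Longest increasing and decreasing subsequences]{An inclusion coupling of
Plancherel shapes and the covariance of the longest increasing and decreasing
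subsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L_n$ and $L_n'$ be the lengths of the longest increasing and the longest
decreasing subsequence of a uniform permutation of $n$ letters. We prove that they
are negatively quadrant dependent for every $n$, and that
\[
-1\le\Cov(L_n,L_n')<0\quad(n\ge2),\qquad
\lim_{n\to\infty}\Cov(L_n,L_n')=-\tfrac34 .
\]
The main tool is a coupling of the exchange chains on Young diagrams of sizes $n-1$
and $n$ under which the two diagrams stay nested. It yields an exact formula for the
covariance in terms of the chance that the extra box travels from the first row to
the first column. The sign follows from a Harris inequality for Plancherel measure
in the dominance order. The constant comes from the scaling limit of the extra box.
The results extend to all of Greene's invariants, and negative dependence extends to
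random words with arbitrary letter frequencies.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}
Take a uniformly random permutation of $n$ letters. Let $L_n$ be the greatest length
of an increasing subsequence and $L_n'$ the greatest length of a decreasing one.
Each has mean asymptotic to $2\sqrt n$ \cite{LS,VK77} and variance asymptotic to
$\gamma n^{1/3}$, where $\gamma=0.813\ldots$ is the variance of the Tracy--Widom
law \cite{BDJ}. An increasing and a decreasing subsequence have at most one common
entry, so one expects the two lengths to compete.

\begin{problem}\label{prob}
Are $L_n$ and $L_n'$ negatively correlated for every $n$? How large is their
covariance as $n\to\infty$?
\end{problem}

The sign question is folklore. We recall it being attributed to Bollob\'as and
Winkler \cite{BW}, in whose setting $L_n$ and $L_n'$ are the height and width of a
random two-dimensional order, but we have not been able to confirm that attribution.
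We know of no earlier answer to either question.

The usual route to results on $L_n$ is to give the number of letters a Poisson
distribution. Here that changes the answer. In the Poisson model both lengths are
increasing functions of a Poisson point process, so they are \emph{positively}
correlated by Harris's inequality \cite{Harris60}.

\subsection{Main result}
Let $\Y_n$ be the set of partitions of $n$, and let $f^\lambda$ count the standard
tableaux of shape $\lambda$. The Robinson--Schensted shape of a uniform permutation
has the \emph{Plancherel law} $\pi_n(\lambda)=(f^\lambda)^2/n!$. Write $\lambda'$
for the conjugate partition, and put
\[
S_i(\lambda)=\lambda_1+\dots+\lambda_i,\qquad
S_j'(\lambda)=\lambda_1'+\dots+\lambda_j' .
\]
By Greene's theorem \cite{Greene}, $S_i$ is the largest size of a union of $i$
increasing subsequences, and $S_j'$ is the largest size of a union of $j$ decreasing
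ones. In particular $(S_1,S_1')=(L_n,L_n')$.

The \emph{dominance order} on $\Y_n$ is defined by $\lambda\succeq\nu$ if
$S_i(\lambda)\ge S_i(\nu)$ for all $i$. Conjugation reverses it. The words
\emph{increasing} and \emph{decreasing}, for functions on $\Y_n$, refer to this order
and are meant in the weak sense.

\begin{theorem}\label{thm:main}
Let $i,j\ge1$. The following hold under $\pi_n$.
\begin{enumerate}
\item \textup{(Harris inequality.)} If $f,g$ are increasing functions on $\Y_n$,
then $\Cov(f,g)\ge0$.
\item \textup{(Negative dependence.)} For all integers $k,l$,
\[
\Prob(S_i\le k,\ S_j'\le l)\ \le\ \Prob(S_i\le k)\,\Prob(S_j'\le l).
\]
\item \textup{(Uniform bound.)} For every $n$ we have
$-ij\le\Cov(S_i,S_j')\le0$. Moreover $\Cov(S_1,S_1')<0$ when $n\ge2$.
\item \textup{(Limit.)} For fixed $i,j$, we have
$\Cov(S_i,S_j')\to-\frac34\,ij$ as $n\to\infty$.
\end{enumerate}
\end{theorem}

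\begin{corollary}
The lengths $L_n$ and $L_n'$ are strictly negatively correlated for every $n\ge2$,
and their covariance tends to $-3/4$.
\end{corollary}

The proof compares two Markov chains, one on $\Y_{n-1}$ and one on $\Y_n$. Each
moves by removing a box and then adding a box. We couple them so that the larger
diagram always equals the smaller one plus a single \emph{extra box}. The covariance
is then an integral over time of transition probabilities of that box
(equation~\eqref{eq:identity}).

\subsection{Consequences}
\emph{Correlation coefficients.} Part (4) and the variance asymptotics give
\[
\Corr(L_n,L_n')\sim-\frac{3}{4\gamma}\,n^{-1/3}.
\]
By bilinearity, part (4) also gives $\Cov(\lambda_i,\lambda_j')\to-3/4$ for every
fixed row $i$ and column $j$.

\emph{Distance from independence.} By Hoeffding's covariance identity and part (2),
\[
\sum_{k,l}\bigl|\Prob(L_n\le k,\,L_n'\le l)-\Prob(L_n\le k)\Prob(L_n'\le l)\bigr|
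=-\Cov(L_n,L_n').
\]
The total discrepancy from independence is therefore at most $1$ for every $n$.

\emph{Other models.} With a Poisson number of letters, the covariance tends to
$+1/4$ (Corollary~\ref{cor:poisson}). Parts (1) and (2) remain true for words with
independent letters drawn from any distribution on a finite alphabet
(Theorem~\ref{thm:words}).

\subsection{Relation to previous work}
\emph{The coupling.} The method is taken from Virtanen \cite{Virtanen}, who couples
exchange chains on adjacent layers of order ideals to prove the Chan--Pak rank
inequality. In that argument, adding an element changes each endpoint probability in
a known direction. Since endpoint probabilities sum to one, the moves of the added
element have enough rate to absorb the changes. For Young diagrams this absorption is
given by exact identities (Lemma~\ref{lem:endpoint}). Virtanen uses a stationary law
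of the coupled chain, whereas we use its evolution in time.

The exchange chain for Plancherel measure appears in Fulman \cite{Fulman}. Li
\cite{Li} recently coupled two copies of it, with a different relation between the
diagrams, to prove that the law of $L_n$ is log-concave. Expressing a covariance
through the motion of a single discrepancy is familiar from the exclusion process
\cite{FF}.

\emph{Joint laws of two edges.} After scaling, $L_n$ and $L_n'$ are asymptotically
independent; this follows from the methods of Borodin, Okounkov and Olshanski
\cite{BOO}. It gives a covariance of size $o(n^{1/3})$ and no information on the
sign. The closest sharp results that we know concern other models. Bornemann
\cite{Bornemann} found the leading term of the correlation between the extreme GUE
eigenvalues. Baik and Jenkins \cite{BJ} showed by Riemann--Hilbert analysis that the
maximal crossing and nesting of a \emph{Poissonized} matching have covariance tending
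to $1/4$. Our theorem is at fixed size, and its asymptotic input is only the limit
shape and the first-order growth of the first rows.

\emph{Dominance order.} The half of Lemma~\ref{lem:mono} about removing a box is a
theorem of Bufetov and Gorin \cite{BG}. O'Donnell and Wright \cite{OW} constructed
related dominance couplings for random words. The passage from a monotone chain to a
correlation inequality follows Harris \cite{Harris77}. The limiting motion of the
extra box is the one associated with the free Ornstein--Uhlenbeck process; see Biane
\cite{Biane}.

\subsection{Small cases}
The values below follow directly from the numbers $f^\lambda$. They are not used in
the proofs.
\begin{center}
\begin{tabular}{ccccc}
\toprule
$n$ & $2$ & $3$ & $4$ & $5$\\
\midrule
$\Cov(L_n,L_n')$ & $-1/4$ & $-1/3$ & $-49/144$ & $-217/576$\\
\bottomrule
\end{tabular}
\end{center}

\subsection{Organization}
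Section~\ref{sec:prelim} lists the results we quote.
Sections~\ref{sec:endpoint}--\ref{sec:coupled} study the endpoint probabilities, the
exchange chain and the coupled generator. Section~\ref{sec:identity} derives the
covariance identity and parts (1)--(3) of Theorem~\ref{thm:main}.
Section~\ref{sec:motion} finds the scaling limit of the extra box, and
Section~\ref{sec:limit} deduces part (4). Section~\ref{sec:words} treats words.

\section{Notation and classical results}\label{sec:prelim}

We identify partitions with Young diagrams, with row $1$ on top. The \emph{content}
$c_a$ of a box $a$ is its column index minus its row index. The sets of addable and
removable boxes of $\lambda$ are $\Add(\lambda)$ and $\Rem(\lambda)$. In each set,
content decreases strictly as the row index increases.

For $\lambda\in\Y_m$, $b\in\Add(\lambda)$ and $a\in\Rem(\lambda)$, the
\emph{endpoint probabilities} are
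\[
U_\lambda(b)=\frac{f^{\lambda+b}}{(m+1)f^\lambda},\qquad
D_\lambda(a)=\frac{f^{\lambda-a}}{f^\lambda}.
\]
They are zero at all other boxes. By the branching rules, $U_\lambda$ has total mass
one, and so does $D_\lambda$ when $m\ge1$. We write $U$ and $D$ for the Markov
kernels that add and remove a box with these probabilities. They satisfy
\begin{equation}\label{eq:balance}
\pi_m(\lambda)U_\lambda(b)=\frac{f^\lambda f^{\lambda+b}}{(m+1)!}
=\pi_{m+1}(\lambda+b)D_{\lambda+b}(b).
\end{equation}

Let $\sigma$ be the semicircle law, with density $\sqrt{4-y^2}/(2\pi)$ on $[-2,2]$.
We quote three results.

\smallskip
\noindent(F1) \emph{Kerov's formulas} \cite{Kerov93,Kerov00}. For $\lambda\in\Y_m$,
\[
G_\lambda(z):=\frac1z\prod_{a\in\lambda}\frac{(z-c_a)^2}{(z-c_a)^2-1}
=\sum_b\frac{U_\lambda(b)}{z-c_b},\qquad
z-\frac1{G_\lambda(z)}=m\sum_a\frac{D_\lambda(a)}{z-c_a}.
\]

\noindent(F2) \emph{The first rows} \cite{LS,VK77}. For each fixed $r$,
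$\lambda_r/\sqrt n\to2$ in probability under $\pi_n$.

\smallskip
\noindent(F3) \emph{The semicircle law} \cite{Kerov93,IO}. Under $\pi_n$, the random
measure that puts mass $U_\lambda(b)$ at $c_b/\sqrt n$ converges weakly to $\sigma$
in probability.

\smallskip
The union bound $\Prob(L_n\ge k)\le\binom nk/k!\le(e^2n/k^2)^k$ gives
\begin{equation}\label{eq:tail}
\Prob\bigl(\max(\lambda_1,\lambda_1')>3\sqrt n\bigr)=O(e^{-c\sqrt n})
\end{equation}
for some $c>0$. So the convergence in (F2) holds in every $L^p$ with $p<\infty$.
We also use Chebyshev's sum inequality: two nondecreasing functions of one real
random variable have nonnegative covariance.

\section{Endpoint probabilities}\label{sec:endpoint}

For boxes of different contents put $\theta(a,b)=(c_a-c_b)^{-2}$. Suppose that $a$
and then $b$ are added to a diagram. Their contents differ, and $\theta(a,b)=1$
exactly when they share a side. If they do not, they can also be added in the
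opposite order.

\begin{lemma}\label{lem:endpoint}
Let $\mu\in\Y_m$, $d\in\Add(\mu)$ and $\lambda=\mu+d$. For $b\in\Add(\lambda)$ and
$a\in\Rem(\mu)$,
\begin{equation}\label{eq:ratio}
U_\mu(b)=\bigl(1-\theta(b,d)\bigr)U_\lambda(b),\qquad
(m+1)D_\lambda(a)=\bigl(1-\theta(a,d)\bigr)\,mD_\mu(a).
\end{equation}
With sums over these same ranges,
\begin{gather}
\sum_b\theta(b,d)U_\lambda(b)=U_\mu(d),\qquad
m\sum_a\theta(a,d)D_\mu(a)=(m+1)D_\lambda(d)-1,\label{eq:mass}\\
\sum_b\frac{U_\lambda(b)}{c_b-c_d}=0,\qquad
m\sum_a\frac{D_\mu(a)}{c_d-c_a}=c_d.\label{eq:first}
\end{gather}
\end{lemma}

\begin{proof}
By (F1), $G_\mu(z)=G_\lambda(z)\bigl(1-(z-c_d)^{-2}\bigr)$. Comparing residues of
$G$ at $c_b$, and of $1/G$ at $c_a$, gives \eqref{eq:ratio}.

We have $\Add(\mu)\setminus\{d\}\subseteq\Add(\lambda)$ and
$\Rem(\lambda)\setminus\{d\}\subseteq\Rem(\mu)$. Summing \eqref{eq:ratio} and using
the unit masses therefore gives \eqref{eq:mass}.

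Finally, $c_d$ is a zero of $G_\lambda$ and a pole of $G_\mu$. Substituting $z=c_d$
in (F1) gives \eqref{eq:first}.
\end{proof}

By \eqref{eq:ratio}, the influence of the box $d$ on another corner weakens with
distance. This has the following consequence.

\begin{lemma}\label{lem:mono}
The kernels $U$ and $D$ map increasing functions to increasing functions.
\end{lemma}

\begin{proof}
The dominance order is generated by pairs $\lambda=\mu+a$ and $\nu=\mu+b$, where $a$
lies in row $p$ and $b$ lies in row $q>p$. For such a pair,
$S_r(\lambda)=S_r(\nu)+1$ when $p\le r<q$, and $S_r(\lambda)=S_r(\nu)$ otherwise.
It suffices to couple one step from $\lambda$ with one step from $\nu$ so that
dominance is preserved.

A corner $x$ above row $p$ has $c_x>c_a>c_b$. A corner below row $q$ has
$c_x<c_b<c_a$. Hence \eqref{eq:ratio} gives
\begin{align*}
U_\lambda(x)&\ge U_\nu(x),& D_\lambda(x)&\le D_\nu(x)&&\text{above row }p,\\
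U_\lambda(x)&\le U_\nu(x),& D_\lambda(x)&\ge D_\nu(x)&&\text{below row }q.
\end{align*}
Choose the rows of the two moves as the quantiles of one uniform random variable.
Let $r<p$ or $r\ge q$. In an up step, if $\nu$ gains a box in its first $r$ rows,
then so does $\lambda$. In a down step, if $\lambda$ loses a box from its first $r$
rows, then so does $\nu$. So the inequality for $S_r$ is preserved. For $p\le r<q$,
one step reduces $S_r(\lambda)-S_r(\nu)$ by at most one, and the inequality is again
preserved.
\end{proof}

\section{The exchange chain on a layer}\label{sec:exchange}

For $m\ge1$, let $K_m=DU$ be the kernel on $\Y_m$ that removes a box and then adds
one. The \emph{exchange chain} has generator and semigroup
\[
Q_m=m(K_m-\Id),\qquad P^{(m)}_s=e^{sQ_m}.
\]

\begin{proposition}\label{prop:exchange}
The exchange chain is irreducible and reversible with respect to $\pi_m$. Each
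$P^{(m)}_s$ maps increasing functions to increasing functions.
\end{proposition}

\begin{proof}
By \eqref{eq:balance}, the operators $D$ and $U$ are adjoint, so $K_m$ is
self-adjoint in $L^2(\pi_m)$. Every relocation of one box has positive rate, and
such moves connect each diagram to the single row. The last assertion follows from
Lemma~\ref{lem:mono}, because $P^{(m)}_s$ is a convex combination of powers of $K_m$.
\end{proof}

\section{The coupled generator on nested pairs}\label{sec:coupled}

Fix $n\ge2$. A nested pair $\mu\subset\mu+d$ is recorded as an element of
\[
\mathcal C_n=\{(\mu,d):\mu\in\Y_{n-1},\ d\in\Add(\mu)\}.
\]
The two projections are $\pr_1(\mu,d)=\mu$ and $\pr_2(\mu,d)=\mu+d$. We give
$\mathcal C_n$ the measure
\[
\widetilde\pi_n(\mu,d)=\pi_{n-1}(\mu)U_\mu(d)=f^\mu f^{\mu+d}/n!,
\]
whose marginals are $\pi_{n-1}$ and $\pi_n$.

From now on $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to
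$L^2(\widetilde\pi_n)$. A function on $\Y_{n-1}$ is regarded as a function on
$\mathcal C_n$ through $\pr_1$. For a function $g$ on $\Y_n$ we write
$\widehat g=g\circ\pr_2$. The orthogonal projection onto functions of $\mu$ is
\[
\Pi F(\mu)=\sum_dU_\mu(d)F(\mu,d).
\]

Define kernels $\tD$ from $\mathcal C_n$ to $\mathcal C_{n-1}$, and $\tU$ from
$\mathcal C_{n-1}$ to $\mathcal C_n$, as follows.
\begin{center}
\begin{tabular}{llll}
\toprule
kernel & from & to & probability\\
\midrule
$\tD$ & $(\mu,d)$ & $(\mu-a,\,d)$ & $(1-\theta(a,d))\,D_\mu(a)$\\
      &           & $(\mu-a,\,a)$ & $\theta(a,d)\,D_\mu(a)$\\
\midrule
$\tU$ & $(\kappa,e)$ & $(\kappa+b,\,e)$ & $(1-\theta(b,e))\,U_{\kappa+e}(b)$\\
      &              & $(\kappa+e,\,b)$ & $\theta(b,e)\,U_{\kappa+e}(b)$\\
\bottomrule
\end{tabular}
\end{center}
Here $a$ ranges over $\Rem(\mu)$ and $b$ over $\Add(\kappa+e)$. A move of positive
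probability is legal, by the observation that opens Section~\ref{sec:endpoint}. Put
\[
A=(n-1)(\tD\tU-\Id).
\]

\begin{proposition}\label{prop:coupled}
The generator $A$ is self-adjoint and commutes with $\Pi$. For functions $h$ on
$\Y_{n-1}$ and $g$ on $\Y_n$,
\begin{equation}\label{eq:marginals}
Ah=Q_{n-1}h,\qquad (A+\Pi-\Id)\,\widehat g=\widehat{Q_ng}.
\end{equation}
\end{proposition}

Thus $A+\Pi-\Id$ generates a coupling of the two exchange chains that preserves
inclusion. The term $\Pi-\Id$ resamples the extra box at rate one.

\begin{proof}
\emph{Symmetry.} Suppose that $(\mu,d)$ and $(\kappa,e)$ are joined by a move, and
let $\lambda=\mu+d$. Let $t$ be the factor $\theta$ or $1-\theta$ attached to the
move; it is the same in both directions. The stationary flow in either direction is
$t\,f^\kappa f^\lambda/n!$. So $\tD$ and $\tU$ are adjoint, and $A$ is self-adjoint.

\emph{The smaller diagram.} Under $\tD$ it takes a $D$-step. Under $\tU$ it gains a
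box $b\ne e$ with probability $U_\kappa(b)$, by \eqref{eq:ratio}. It gains $e$ with
probability $U_\kappa(e)$, by \eqref{eq:mass}. This proves the first identity in
\eqref{eq:marginals}. Being self-adjoint and preserving the range of $\Pi$, the
operator $A$ commutes with $\Pi$.

\emph{The larger diagram.} Under $\tU$ it takes a $U$-step. Under $\tD$, by
\eqref{eq:ratio} and \eqref{eq:mass}, the diagram $\lambda=\mu+d$ loses $a\ne d$ with
probability $nD_\lambda(a)/(n-1)$. It loses $d$ with probability
$(nD_\lambda(d)-1)/(n-1)$. Therefore
\[
(n-1)\,\tD\tU\widehat g\,(\mu,d)=n\,K_ng(\lambda)-Ug(\mu).
\]
Since $Ug=\Pi\widehat g$, this is the second identity.
\end{proof}

\section{The covariance identity}\label{sec:identity}

Write $\nabla=\Id-\Pi$. Then $\Pi(\nabla F\cdot\nabla H)(\mu)$ is the covariance of
$F(\mu,d)$ and $H(\mu,d)$ when $d$ has law $U_\mu$.

\begin{proposition}\label{prop:cov}
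For functions $f,g$ on $\Y_n$, put $g_s=P^{(n)}_sg$. Then
\begin{equation}\label{eq:cov}
\nabla\widehat{g_s}=e^{-s}\,\nabla e^{sA}\widehat g,\qquad
\Cov(f,g)=n\int_0^\infty\langle\nabla\widehat f,\nabla\widehat{g_s}\rangle\,ds .
\end{equation}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:coupled}, $\widehat{g_s}=e^{-s\nabla}e^{sA}\widehat g$.
Since $\nabla$ is a projection, the first formula follows.

By Proposition~\ref{prop:exchange}, $g_s$ converges exponentially fast to the mean
of $g$. Hence $\Cov(f,g)=-\int_0^\infty\E[f\,Q_ng_s]\,ds$. By \eqref{eq:balance},
$\E[f\,K_ng_s]=\langle\Pi\widehat f,\Pi\widehat{g_s}\rangle$. So
$-\E[f\,Q_ng_s]=n\langle\nabla\widehat f,\nabla\widehat{g_s}\rangle$.
\end{proof}

Fix $i,j\ge1$. Let $R\subseteq\mathcal C_n$ be the event that $d$ lies in the first
$i$ rows, and $C$ the event that it lies in the first $j$ columns. Put
$u=\Pi\one_R$ and $u'=\Pi\one_C$.

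We have $S_i(\mu+d)=S_i(\mu)+\one_R$, so $\nabla\widehat{S_i}=\nabla\one_R$.
Likewise $\nabla\widehat{S_j'}=\nabla\one_C$. Proposition~\ref{prop:cov} becomes
\begin{equation}\label{eq:identity}
\Cov(S_i,S_j')=n\int_0^\infty e^{-s}\Bigl[\langle\one_R,e^{sA}\one_C\rangle
-\langle u,P^{(n-1)}_su'\rangle\Bigr]\,ds .
\end{equation}
The first term in brackets is the probability, for the stationary chain with
generator $A$, that the extra box is in $R$ at time $0$ and in $C$ at time $s$.

\begin{lemma}\label{lem:bounds}
\begin{enumerate}
\item For each $\mu$ and $s\ge0$, $e^{sA}\one_C(\mu,d)$ is a nonincreasing function
of $c_d$.
\item We have $\|u\|\le i/\sqrt n$ and $\|u'\|\le j/\sqrt n$.
\item For every $s\ge0$,
$\ 0\le\langle\one_R,e^{sA}\one_C\rangle\le\langle u,P^{(n-1)}_su'\rangle\le ij/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For fixed $\mu$, the diagram $\mu+d$ increases in dominance order with $c_d$.
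The function $P^{(n)}_sS_j'$ is decreasing, by Proposition~\ref{prop:exchange}. By
\eqref{eq:cov}, its value at $\mu+d$ equals $e^{-s}e^{sA}\one_C(\mu,d)$ plus a
function of $\mu$.

(2) This estimate is due to Vershik and Kerov \cite{VK85}. Let $b_r(\mu)$ be the
first box of row $r$ outside $\mu$. The map $\mu\mapsto\mu+b_r(\mu)$ is injective on
the diagrams for which this box is addable. Summing over those diagrams,
\[
\sum_\mu\pi_{n-1}(\mu)\,U_\mu(b_r(\mu))^2
=\frac1n\sum_\mu\pi_n(\mu+b_r(\mu))\le\frac1n .
\]
Apply the triangle inequality over $r\le i$. The bound for $u'$ follows by
conjugation.

(3) The indicator $\one_R$ is nondecreasing in $c_d$. By (1) and Chebyshev's
inequality, $\Pi(\one_R\,e^{sA}\one_C)\le u\cdot P^{(n-1)}_su'$. Average over $\mu$.
The last inequality follows from (2), as $P^{(n-1)}_s$ is a contraction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(1)--(3)}]
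The case $n=1$ is trivial. Let $f,g$ be increasing. Then $g_s$ is increasing, so
$\widehat f$ and $\widehat{g_s}$ are nondecreasing in $c_d$ for fixed $\mu$. By
Chebyshev's inequality the integrand in \eqref{eq:cov} is nonnegative. This proves
part (1).

The indicator of $\{S_i\le k\}$ is decreasing and that of $\{S_j'\le l\}$ is
increasing. So part (2) follows from part (1).

The bounds in part (3) follow from \eqref{eq:identity} and
Lemma~\ref{lem:bounds}(3). If $i=j=1$ and $n\ge2$, then $R\cap C=\varnothing$, while
$u$ and $u'$ are positive. The integrand in \eqref{eq:identity} is continuous,
nonpositive, and negative at $s=0$. Hence the covariance is negative.
\end{proof}

\section{The motion of the extra box}\label{sec:motion}

From here on $i,j$ are fixed and $n\to\infty$. Put $\delta_n=\E u$ and
$\delta_n'=\E u'$, and define
\[
w_s=e^{sA}\one_R/\delta_n,\qquad v_s=e^{sA}\one_C/\delta_n' .
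\]
By reversibility, these are the densities at time $s$ of the chain started from
$\widetilde\pi_n$ conditioned on $R$ and on $C$, respectively. We show first that the
conditioning has little effect on the smaller diagram.

\begin{lemma}\label{lem:flat}
We have $\sqrt n\,\delta_n\to i$ and $\sqrt n\,\delta_n'\to j$. Uniformly in
$s\ge0$,
\[
\|\Pi w_s-1\|\to0,\qquad\|\Pi v_s-1\|\to0 .
\]
\end{lemma}

\begin{proof}
Run the kernel $U$ from the empty diagram. Then $\delta_m$ is the probability that
the $m$th box falls in the first $i$ rows, so
$\delta_m=\E_{\pi_m}S_i-\E_{\pi_{m-1}}S_i$.

Condition on the diagrams at times $m-1$ and $m+1$. If the two intervening boxes can
be added in either order, the two orders are equally likely. Otherwise the later box
lies in the same row as the earlier one or in the next row. Hence
$\delta_{m+1}\le\delta_m$.

By (F2) and \eqref{eq:tail}, $\E_{\pi_m}S_i\sim2i\sqrt m$. Averaging $\delta_m$ over
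$n\le m\le(1+\varepsilon)n$ gives
\[
\liminf_{n\to\infty}\sqrt n\,\delta_n\ge2i\,
\frac{\sqrt{1+\varepsilon}-1}{\varepsilon}.
\]
The right side tends to $i$ as $\varepsilon\to0$. On the other hand
$\delta_n\le\|u\|\le i/\sqrt n$. Thus $\sqrt n\,\delta_n\to i$, and
\[
\|u/\delta_n-1\|^2\le\frac{i^2}{n\delta_n^2}-1\longrightarrow0 .
\]
Since $\Pi w_s=P^{(n-1)}_s(u/\delta_n)$, the same bound holds for $\Pi w_s$.
Conjugation gives the remaining statements.
\end{proof}

Write $y_a=c_a/\sqrt n$ for the scaled content of a box. A function $F$ of a real
variable defines the function $F(y_d)$ of a nested pair, which we also call $F$. For
a polynomial $F$, define the polynomials
\[
T_F(y,z)=\frac{F(z)-F(y)-F'(y)(z-y)}{(z-y)^2},\qquad
H_F(y)=\int T_F(y,z)\,d\sigma(z),
\]
and set $\mathcal LF=-yF'+2H_F$.

\begin{lemma}\label{lem:generator}
For each polynomial $F$ there are functions $\varepsilon_n$ on $\Y_{n-1}$ with
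$\|\varepsilon_n\|\to0$ such that
$|AF-\mathcal LF|\le\varepsilon_n(\mu)$ at every $(\mu,d)\in\mathcal C_n$.
\end{lemma}

\begin{proof}
We have $\theta(a,d)=n^{-1}(y_a-y_d)^{-2}$. The table of moves and \eqref{eq:first}
give the exact formulas
\begin{align}
n(\tD F-F)(\mu,d)&=\sum_aD_\mu(a)\,T_F(y_d,y_a)-\frac n{n-1}\,y_dF'(y_d),
\label{eq:down}\\
n(\tU F-F)(\kappa,e)&=\sum_bU_{\kappa+e}(b)\,T_F(y_e,y_b).\label{eq:up}
\end{align}
Also $AF=(n-1)\bigl[(\tD F-F)+\tD(\tU F-F)\bigr]$.

All these quantities are bounded by a power of $n$. By \eqref{eq:tail} we may
therefore assume that $\mu_1,\mu_1'\le3\sqrt n$, so that every scaled content
involved lies in $[-4,4]$ for large $n$. On this event the right sides of
\eqref{eq:down} and \eqref{eq:up} are bounded. It remains to prove that the error
tends to zero in probability, uniformly in $d$.

Let $G(z)=\int(z-y)^{-1}d\sigma(y)$, so that $z-1/G(z)=G(z)$. By (F1) and (F3),
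$\sqrt n\,G_\mu(\sqrt n\,z)\to G(z)$ in probability, uniformly on the circle
$|z|=5$. The second formula in (F1) then shows that the moments of $y_a$ under
$D_\mu$ converge to those of $\sigma$.

The diagram $\kappa+e$ reached by a $\tD$-step differs from $\mu$ in at most two
boxes. By the product formula in (F1), this changes $G_\mu(\sqrt n\,z)$ on the circle
by a factor $1+O(1/n)$. So the moments of $y_b$ under $U_{\kappa+e}$ also converge to
those of $\sigma$, uniformly over the possible steps.

Consequently the right side of \eqref{eq:down} is $H_F(y_d)-y_dF'(y_d)+o(1)$, and
that of \eqref{eq:up} is $H_F(y_e)+o(1)$. Finally $\tD H_F=H_F+O(1/n)$, by
\eqref{eq:down} applied to $H_F$. Adding the two contributions gives
$\mathcal LF$.
\end{proof}

The Chebyshev polynomials $V_0,V_1,\dots$, orthonormal for $\sigma$, have generating
function
\[
\Gamma(y)=\sum_{l\ge0}r^lV_l(y)=\frac1{1-ry+r^2},
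\]
and $V_l(2)=l+1$. They are eigenfunctions of $\mathcal L$. Indeed,
$(\Gamma(z)-\Gamma(y))/(z-y)=r\,\Gamma(y)\Gamma(z)$. Integrating against $\sigma$ in
$z$ and differentiating in $y$ gives $H_\Gamma=r\,\partial_y\Gamma$. Hence
$\mathcal L\Gamma=(2r-y)\,\partial_y\Gamma=-r\,\partial_r\Gamma$, that is,
\begin{equation}\label{eq:eigen}
\mathcal LV_l=-l\,V_l .
\end{equation}
For $s>0$ and $r=e^{-s}$, define the probability density with respect to $\sigma$
\[
k_s(y)=\sum_{l\ge0}(l+1)r^lV_l(y)=\frac{1-r^2}{(1-ry+r^2)^2},\qquad-2\le y\le2 .
\]

\begin{proposition}\label{prop:motion}
For each $s>0$ and each bounded continuous function $\phi$,
\[
\langle w_s,\phi\rangle\to\int\phi(y)\,k_s(y)\,d\sigma(y),\qquad
\langle v_s,\phi\rangle\to\int\phi(y)\,k_s(-y)\,d\sigma(y).
\]
\end{proposition}

\begin{proof}
Put $m_l(s)=\langle w_s,V_l\rangle$. Since $w_s\ge0$, Lemma~\ref{lem:generator} and
\eqref{eq:eigen} give
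\[
|m_l'(s)+l\,m_l(s)|\le\|\Pi w_s\|\,\|\varepsilon_n\|.
\]
By Lemma~\ref{lem:flat}, the right side tends to zero uniformly in $s$.

On $R$, the extra box has content $\mu_p+1-p$ for some $p\le i$. Hence
\[
|m_l(0)-V_l(2)|\le\|\Pi w_0\|\cdot
\Bigl\|\max_{p\le i}\bigl|V_l\bigl((\mu_p+1-p)/\sqrt n\bigr)-V_l(2)\bigr|\Bigr\|,
\]
which tends to zero by (F2) and \eqref{eq:tail}. It follows that
$m_l(s)\to(l+1)e^{-ls}=\int V_l\,k_s\,d\sigma$ for every $l$.

The limiting measure has compact support, so convergence of moments implies weak
convergence. Conjugation gives the statement for $v_s$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}(4)}\label{sec:limit}

We need the asymptotics of
\[
\Theta_n(s)=\langle w_0,v_s\rangle
=\frac{\langle\one_R,e^{sA}\one_C\rangle}{\delta_n\delta_n'} .
\]
The event $R$ has probability tending to zero, so weak convergence alone does not
determine $\Theta_n$. We use in addition that $v_s$ is nonincreasing in $y_d$
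(Lemma~\ref{lem:bounds}(1)). We shall prove that, for every $s>0$,
\begin{equation}\label{eq:edge}
\Theta_n(s)\longrightarrow k_s(-2)=\frac{1-e^{-s}}{(1+e^{-s})^3}.
\end{equation}

For a bounded continuous $\phi\ge0$ with $\sigma(\phi):=\int\phi\,d\sigma>0$, put
\[
N_\phi=\frac{\Pi(\phi v_s)}{\sigma(\phi)},\qquad
\alpha_\phi=\frac1{\sigma(\phi)}\int\phi(y)\,k_s(-y)\,d\sigma(y).
\]
We use four facts.
\begin{itemize}
\item $\E N_\phi\to\alpha_\phi$, by Proposition~\ref{prop:motion}.
\item $\|N_\phi\|$ is bounded, because $N_\phi$ is at most a constant times
$\Pi v_s$.
\item $\Pi\phi\to\sigma(\phi)$ boundedly in probability, by (F3).
\item If $\phi$ vanishes on $(-\infty,2-2\varepsilon]$, then
$\alpha_\phi=k_s(-2)+O_s(\varepsilon)$.
\end{itemize}

\subsection{The upper bound}
Fix a small $\varepsilon>0$, and take $\phi$ supported in
$[2-2\varepsilon,2-\varepsilon]$. Let $\mathcal G$ be the event that
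\[
\mu_i-i>(2-\varepsilon)\sqrt n\quad\text{and}\quad
\Pi\phi(\mu)\ge(1-\varepsilon)\sigma(\phi).
\]
By (F2) and (F3), its probability tends to one.

On $\mathcal G$, every addable box $d$ in the first $i$ rows has scaled content above
the support of $\phi$. Monotonicity gives $v_s(\mu,d)\,\Pi\phi\le\Pi(\phi v_s)$, so
$v_s(\mu,d)\le N_\phi/(1-\varepsilon)$. For every $\mu$, Chebyshev's inequality gives
$\Pi(w_0v_s)\le\Pi w_0\cdot\Pi v_s$. Therefore
\[
\Theta_n(s)\le\frac{\E[\Pi w_0\cdot N_\phi]}{1-\varepsilon}
+\E\bigl[\Pi w_0\cdot\Pi v_s\cdot\one_{\mathcal G^c}\bigr].
\]
By Lemma~\ref{lem:flat}, the first expectation tends to $\alpha_\phi$. The second
tends to zero, since $\Pi w_0\cdot\Pi v_s\to1$ in $L^1$. Letting $\varepsilon\to0$
gives $\limsup\Theta_n(s)\le k_s(-2)$.

\subsection{The lower bound}
Here we first let the extra box move away from the edge for a short time $\tau>0$.
By self-adjointness, $\Theta_n(s+\tau)=\langle w_\tau,v_s\rangle$.

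Take $\phi(y)=\min\{1,\max\{0,\,y-2+\varepsilon\}\}$. Put
$M=\Pi(\phi v_s)/\Pi\phi$, with $M=0$ where $\Pi\phi=0$. Since $\phi$ is
nondecreasing, Chebyshev's inequality gives $0\le M\le\Pi v_s$. In particular $\|M\|$
is bounded. As $N_\phi=M\,\Pi\phi/\sigma(\phi)$, it follows that
$\E M\to\alpha_\phi$.

Let $B$ be the event $y_d>2-\varepsilon$. Outside $B$, monotonicity gives
$v_s(\mu,d)\ge M(\mu)$. So $v_s\ge M-\one_B\,\Pi v_s$ everywhere, and
\[
\Theta_n(s+\tau)\ \ge\ \E[\Pi w_\tau\cdot M]-\langle w_\tau,\one_B\rangle
-\|\Pi w_\tau\|\,\|\Pi v_s-1\| .
\]
By Lemma~\ref{lem:flat} and Proposition~\ref{prop:motion}, the right side tends to
\[
\alpha_\phi-\int_{2-\varepsilon}^2k_\tau\,d\sigma .
\]
Letting $\varepsilon\to0$ gives $\liminf\Theta_n(s+\tau)\ge k_s(-2)$ for all
$s,\tau>0$. Replace $s$ by $s-\tau$ and let $\tau\to0$. This completes the proof of
\eqref{eq:edge}.

\subsection{The integral}
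By Lemma~\ref{lem:flat} and \eqref{eq:edge}, for each $s>0$,
\[
n\langle\one_R,e^{sA}\one_C\rangle\to ij\,k_s(-2),\qquad
n\langle u,P^{(n-1)}_su'\rangle=n\delta_n\delta_n'\,\E[\Pi w_0\cdot\Pi v_s]\to ij .
\]
Both quantities lie in $[0,ij]$, by Lemma~\ref{lem:bounds}(3). We apply dominated
convergence to \eqref{eq:identity} and substitute $r=e^{-s}$:
\[
\lim_{n\to\infty}\Cov(S_i,S_j')
=ij\int_0^1\Bigl(\frac{1-r}{(1+r)^3}-1\Bigr)dr
=ij\Bigl(\frac14-1\Bigr)=-\frac34\,ij .
\]
This proves part (4), and with it Theorem~\ref{thm:main}.\qed

\subsection{The Poisson model}

\begin{corollary}\label{cor:poisson}
If the number $N$ of letters is Poisson with mean $t$, then
$\Cov(L_N,L_N')\to1/4$ as $t\to\infty$.
\end{corollary}

\begin{proof}
Put $\ell_m=\E L_m=\E L_m'$. The covariance equals
$\E[\Cov(L_N,L_N'\mid N)]+\Var(\ell_N)$. The first term tends to $-3/4$, by parts (3)
and (4) of Theorem~\ref{thm:main}.

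The increments of $\ell_m$ lie in $[0,1]$ and are asymptotic to $m^{-1/2}$, by
Lemma~\ref{lem:flat} with $i=1$. Hence
$\ell_N-\ell_{\lfloor t\rfloor}=(1+o(1))(N-\lfloor t\rfloor)/\sqrt t$, uniformly for
$|N-t|\le t^{2/3}$. The remaining values of $N$ contribute $o(1)$ to the second
moment. So $\Var(\ell_N)\to1$.
\end{proof}

\section{Random words}\label{sec:words}

Consider a word of $n$ independent letters from $\{1,\dots,k\}$, with positive
probabilities $x=(x_1,\dots,x_k)$. The first row of its Robinson--Schensted shape is
the greatest length of a weakly increasing subsequence. The first column is the
greatest length of a strictly decreasing one.

\begin{theorem}\label{thm:words}
Parts \textup{(1)} and \textup{(2)} of Theorem~\ref{thm:main} hold for the shape of
this word, for all $n$, $k$ and $x$.
\end{theorem}

We quote two further facts, in which $s_\lambda$ is the Schur polynomial. First, the
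shapes of the successive prefixes of the word form a Markov chain on diagrams with at
most $k$ rows, with kernel $U^x_\lambda(b)=s_{\lambda+b}(x)/s_\lambda(x)$
\cite{OConnell}. Second, let $\Lambda$ have rows $\lfloor Nx_1\rfloor,\dots,
\lfloor Nx_k\rfloor$ in decreasing order. Then
$f^{\Lambda/\nu}/f^\Lambda\to s_\nu(x)$ as $N\to\infty$, for every fixed $\nu$
\cite{VK81}.

\begin{proof}
We first show that $U^x$ preserves increasing functions. Let $\lambda\succeq\nu$ have
at most $k$ rows and differ by the relocation of one box. Such pairs generate the
order on these diagrams. Take $N$ so large that $\Lambda\supseteq\lambda\cup\nu$.

Consider the following Markov chain on saturated chains of diagrams
$\lambda=\lambda^0\subset\lambda^1\subset\dots\subset\Lambda$. Choose an interior
index $t$ uniformly. There are one or two diagrams strictly between $\lambda^{t-1}$
and $\lambda^{t+1}$. According to a fair coin, replace $\lambda^t$ by the largest or
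the smallest of them in dominance order. This is the adjacent transposition chain on
standard tableaux of shape $\Lambda/\lambda$. It is symmetric, irreducible and
aperiodic, so it converges to the uniform law.

The largest choice has partial sums
$\min\{S_r(\lambda^{t-1})+1,\ S_r(\lambda^{t+1})\}$. It is therefore monotone in both
neighbours. By conjugation, so is the smallest choice.

Run the chains for $\lambda$ and $\nu$ with the same indices and coins, starting from
two paths that pass through $\lambda\cup\nu$ and coincide from there on. The paths
remain ordered at every index. Hence the first step of a uniform path from $\lambda$
to $\Lambda$ stochastically dominates that of a uniform path from $\nu$. The former
has law $f^{\Lambda/(\lambda+b)}/f^{\Lambda/\lambda}$, which tends to
$U^x_\lambda(b)$, and similarly for $\nu$. This proves the claim.

Now let $f,g$ be increasing. Let $f_m,g_m$ be their conditional expectations given
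the shape $\mu^m$ of the first $m$ letters. These functions are increasing, by the
claim. Orthogonality of martingale increments gives
\[
\Cov(f,g)=\sum_{m=0}^{n-1}\E\Bigl[\Cov\bigl(f_{m+1}(\mu^{m+1}),\,
g_{m+1}(\mu^{m+1})\bigm|\mu^m\bigr)\Bigr].
\]
Given $\mu^m$, the possible values of $\mu^{m+1}$ are totally ordered by dominance.
Each term is therefore nonnegative, by Chebyshev's inequality. This is part (1), and
part (2) follows from it as before.
\end{proof}

\end{document}
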